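\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\fE}{\mathscr{E}}
\newcommand{\SOS}{\mathsf{SOS}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\avg}{\operatorname*{avg}}

\title{The Time Complexity of Optimizing over Generalized Elliptopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The degree $d$ sum-of-squares (SOS) bound for the maximum cut of a weighted graph on $N$ vertices is the value of a linear optimization over the generalized elliptope $\fE_d^N$. It can be approximated to high precision in time $N^{O(d)}$. We prove, with no complexity assumption, that this is optimal up to the constant in the exponent: for large fixed $d$, every deterministic algorithm needs time $N^{\Omega(d)}$. When $d$ is part of the input, the problem is $\mathsf{EXPTIME}$-complete. Thus, unless $\mathsf{NP}=\mathsf{EXPTIME}$, the relaxation is harder than the problem it relaxes. The fixed-degree lower bound even applies to finding any number between the bounds of degree $d$ and degree $N^c$, for an absolute constant $c>0$.

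The main tool is an SOS lower bound for the rank principle: in degree $B^{\Omega(1)}$, SOS cannot refute that an identity matrix, however large, factors through $\RR^B$. This lets a small quadratic program describe a very long computation.
\end{abstract}

\section{Introduction}

The problem of maximizing a quadratic form over the hypercube,
\[
\mathsf{M}(\bm W):=\max_{\bm x\in\{\pm1\}^N}\bm x^\top\bm W\bm x,
\]
includes the maximum cut problem and the ground state problem for Ising models. It is a linear optimization over the cut polytope $\mathscr C^N$. The SOS hierarchy replaces this polytope by the convex sets
\[
\fE_2^N\supseteq\fE_4^N\supseteq\fE_6^N\supseteq\cdots\supseteq\mathscr C^N,
\]
which Bandeira and Kunisky \cite{BK} call \emph{generalized elliptopes}. The first is the feasible set of the Goemans--Williamson relaxation \cite{GW}. Raising the degree $d$ tightens the relaxation, at the price of a semidefinite program of size $N^{\Theta(d)}$.

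Much is now known about what this price buys. Low degrees do not improve on degree 2 for the Sherrington--Kirkpatrick model \cite{GJJPR}, and a recent preprint shows that beating the Goemans--Williamson ratio is $\mathsf{NP}$-hard \cite{OAI}. Much less is known about whether the price must be paid. The set $\fE_d^N$ lives in dimension only $\binom N2$, and the usual program is just one way to describe it. Another description is given for $d=4$ in \cite{BK}, and particular uses of SOS can be made much faster \cite{GS,HSSS}. Could some algorithm compute the degree $d$ bound in time, say, $2^{O(d)}N^{10}$?

Lower bounds on the size of SOS certificates \cite{LN} and of semidefinite relaxations \cite{LRS,KL} do not answer this question, since they restrict the form of the algorithm. Arguments from the hardness of $\mathsf M(\bm W)$ itself need an assumption, and the customary one, the Exponential Time Hypothesis, has reportedly been refuted (see \cite{MIT}). The closest results that we know concern weaker systems. Berkholz proved $\mathsf{EXPTIME}$-completeness and unconditional time lower bounds for bounded-width resolution and for local consistency \cite{Ber12,Ber13}. The hardness of automating several proof systems has been shown by hiding a large object behind a pigeonhole principle \cite{AM,dR}. That device fails for SOS, which proves the pigeonhole principle in low degree.

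This paper makes two contributions. First, we determine the time complexity of the hierarchy, up to the constant in the exponent. To our knowledge, no unconditional lower bound of this kind was known for SOS. Second, we find a principle that can replace the pigeonhole principle in arguments against SOS: although SOS can count, it cannot in general bound the rank of a matrix.

\section{Main Results}

\subsection{Preliminaries}

\paragraph{Pseudoexpectations.}
For even $d$, a \emph{degree $d$ pseudoexpectation} is a linear functional $\tE$ on the functions of degree at most $d$ on $\{\pm1\}^N$, with $\tE1=1$ and $\tE p^2\ge0$ whenever $\deg p\le d/2$. The set $\fE_d^N$ consists of the matrices $(\tE x_ix_j)$; see \cite[Appendix A]{BK}. We put
\[
\SOS_d(\bm W):=\max_{\bm X\in\fE_d^N}\la\bm W,\bm X\ra .
\]
For a graph $G$ with nonnegative weights, $\SOS_d(G)$ is this quantity for the quadratic form giving the weight of a cut.

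Write $\|p\|$ for the sum of the absolute values of the coefficients of a polynomial $p$. We use three standard facts. The Cauchy--Schwarz inequality holds for $\tE$. We have $|\tE p|\le\|p\|$. A nonnegative function of at most $d/2$ variables is a square, so it has nonnegative pseudoexpectation.

The feasible moment vectors are bounded, and they contain a ball of radius $N^{-O(d)}$ about the moments of the uniform distribution. The ellipsoid method \cite{GLS} therefore approximates $\SOS_d(G)$ within $\varepsilon$ in time $\min(N^{O(d)},2^{O(N)})$, times a polynomial in the bit length of the weights and in $\log(1/\varepsilon)$.

\paragraph{Polynomial systems.}
Let $\mathcal S$ be a system of polynomial equations $g=0$ in real unknowns.

\begin{definition}
We write $p\equiv0$ \emph{with degree $t$ and weight $K$} if $p=\sum_{g\in\mathcal S}g\,p_g$, where $\deg g+\deg p_g\le t$ and $\sum_g\|p_g\|\le K$. We write $p\succeq0$ if this holds after subtracting from $p$ a sum of squares of degree at most $t$. A \emph{refutation} is a certificate that $-1\succeq0$.
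\end{definition}

\begin{definition}
An \emph{$(h,K)$-pseudosolution} of $\mathcal S$ is a linear functional $\mathcal L$ on polynomials of degree at most $h$ such that:
\begin{enumerate}
\item $\mathcal L(1)=1$, and $\mathcal L(gp)=0$ whenever $g\in\mathcal S$ and $\deg g+\deg p\le h$.
\item $\mathcal L(p^2w)\ge0$ whenever $2\deg p+\deg w\le h$ and $\|w-1\|\le1/K$.
\end{enumerate}
\end{definition}
\noindent
Taking $w=1$ shows that a pseudosolution excludes refutations of degree $h$. The extra room in Condition 2 will let us move pseudosolutions to the hypercube.

\paragraph{Machines.}
Running times refer to deterministic random access machines. We fix a one-tape Turing machine $U$ that simulates any such machine with polynomial overhead. We assume that $U$ accepts by stopping on its first cell, with a designated state and symbol.

\subsection{Time Complexity of $\fE_d^N$}

\begin{theorem}\label{thm:time}
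There is an absolute constant $c>0$ such that, for every sufficiently large even $d$, neither of the following can be done in time $O(N^{cd})$.
\begin{enumerate}
\item Given a graph $G$ on $N$ vertices with nonnegative integer weights of $O(d^5\log N)$ bits, compute $\SOS_d(G)$ with additive error $1/3$.
\item Given $G$ with nonnegative integer weights of at most $N$ bits, and an integer $\theta$, distinguish $\SOS_d(G)\le\theta-1$ from $\SOS_{2\lceil N^c\rceil}(G)\ge\theta$.
\end{enumerate}
\end{theorem}
\noindent
Part 2 rules out fast optimization over \emph{every} relaxation lying between $\fE_{2\lceil N^c\rceil}^N$ and $\fE_d^N$, however it is described.

\begin{theorem}\label{thm:exp}
Fix an integer $a\ge1$. Given a graph $G$ with nonnegative integer weights, an even $d$ and an integer $\theta$, it is $\mathsf{EXPTIME}$-complete to distinguish $\SOS_d(G)\le\theta-1$ from $\SOS_{d^a}(G)\ge\theta$.
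\end{theorem}
\noindent
In particular, no polynomial-time algorithm approximates, within any fixed polynomial, the least degree at which SOS proves that all cuts have weight less than $\theta$.

\begin{remark}
These theorems concern approximation to many digits, which is what the ellipsoid method provides. They do not exclude fast approximation of $\SOS_d(G)$ within a constant relative error, nor fast algorithms for unweighted graphs, and we leave both questions open. They also say nothing about small degrees such as $d=4$.
\end{remark}

Both theorems follow from one reduction.

\begin{theorem}\label{thm:red}
There are an absolute constant $C$ and an algorithm with the following behavior. Its input is a string $z$, a power of two $n\ge\max(|z|,C)$, an integer $k\ge2$ and an even $H\ge Ck$. In time $(nH)^C$ it outputs an integer $\theta$ and a graph $G$ with nonnegative integer weights at most $(nH)^{CH^5}$.
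\begin{enumerate}
\item If $U$ accepts $z$ in fewer than $n^k$ steps, then $\SOS_d(G)\le\theta-1$ for all even $d\ge Ck$.
\item Otherwise, $\SOS_H(G)\ge\theta$.
\end{enumerate}
\end{theorem}

\subsection{The Rank Principle}

The graph in Theorem~\ref{thm:red} is far too small to hold a computation of length $n^k$. The next result shows that SOS cannot detect this.

\begin{theorem}\label{thm:rank}
Let $h\ge2$, $B\ge30h^6$ and $D\ge1$. The system
\[
\bm R\bm E=\bm I_D,\qquad \bm R\in\RR^{D\times B},\quad\bm E\in\RR^{B\times D},
\]
has an $(h,(BD)^{O(h^3)})$-pseudosolution.
\end{theorem}
\noindent
There is no upper limit on $D$. The asymmetry between $\bm R$ and $\bm E$ is essential. If we also impose $\bm R=\bm E^\top$, then $\|\bm I_B-\bm E\bm E^\top\|_F^2\equiv B-D$ gives a refutation of degree 4 as soon as $D>B$. Our pseudosolution escapes such arguments by making $\bm R$ and $\bm E$ very large. Lower bounds for rank principles in other proof systems, notably polynomial calculus, appear in \cite{GGPS,GGRT}.

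\subsection{From Computations to the Hypercube}

We prove Theorem~\ref{thm:red} in three steps. The first expresses a computation as a large but very regular system.

\begin{definition}
A \emph{generator} is a fixed Turing machine with a read-only input tape and one work tape. Let $n\ge|z|$ be a power of two, and let $m=k\log n$. Give the generator the input $z$ and a work tape of $m$ cells holding $v\in\{0,1\}^m$. When started in its $l$th initial state, for $l\in[6]$, it must halt with an output $Z_l(v)$. This output is $0$, or $1$, or the name $u\in\{0,1\}^m$ of an unknown $Y_u$. The resulting \emph{uniform system of length $k$} is
\[
Z_1(v)Z_2(v)Z_3(v)Z_4(v)=Z_5(v)+Z_6(v)\qquad\text{for all }v\in\{0,1\}^m.
\]
\end{definition}

\begin{lemma}\label{lem:robust}
There are a generator and a constant $C_1$ such that the following holds for $n\ge\max(|z|,C_1)$ and $k\ge2$. If $U$ accepts $z$ in fewer than $n^k$ steps, the uniform system of length $C_1k$ has a refutation of degree $C_1$ and weight $n^{C_1k}$. Otherwise it has a solution with values in $\{0,1\}$.
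\end{lemma}
\noindent
The point is the bound on the weight. Following the computation gate by gate would give weight exponential in $n^k$. We instead attach a redundant encoding to every configuration, an idea due to Kalai, Raz and Rothblum \cite{KRR}. Their argument uses a polylogarithmic number of queries. We use a different encoding, together with positive semidefiniteness, to reach constant degree.

The second step compresses the system.

\begin{lemma}\label{lem:compress}
Fix a generator. Given $z,n,k$ and $h\ge\max(k,3)$, one can construct in time $(nh)^{O(1)}$ a system $\mathcal S$ of equations of degree at most 3, with integer coefficients bounded by $(nh)^{O(1)}$, such that:
\begin{enumerate}
\item If the uniform system of length $k$ has a solution in $\{0,1\}$, then $\mathcal S$ has an $(h,(nh)^{O(h^4)})$-pseudosolution.
\item If it has a refutation of degree $O(1)$ and weight $n^{O(k)}$, then $\mathcal S$ has a refutation of degree $O(k)$ and weight $(nh)^{O(k)}$.
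\end{enumerate}
\end{lemma}

The third step passes from real unknowns to the hypercube. It rests on the construction of Grigoriev \cite{Gri} and Laurent \cite{Lau}, in which a sum of signs takes a value that no true assignment could give it.

\begin{lemma}\label{lem:cube}
Let $\mathcal S$ have integer coefficients and degree at most 3. Let $S$ bound its number of unknowns, its number of equations, and every $\|g\|$. Given an even $H\ge2$ and an integer $K\ge1$, one can construct in time $(SH\log 2K)^{O(1)}$ a symmetric integer matrix $\bm W$, of order $(SH)^{O(1)}$ and with entries bounded by $(SHK)^{O(1)}$, such that:
\begin{enumerate}
\item If $\mathcal S$ has a $(3H,K)$-pseudosolution, then $\SOS_H(\bm W)\ge0$.
\item If $\mathcal S$ has a refutation of degree $t\ge1$ and weight $K'$, then $\SOS_d(\bm W)\le-(K')^{-2}(SHK)^{-O(t)}$ for all even $d\ge4t+20$.
\end{enumerate}
\end{lemma}

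\section{Notations}

Matrices and vectors are in boldface. Logarithms are in base 2, and $\avg$ denotes a uniform average. We write $p\equiv q$ for $p-q\equiv0$, and $p\preceq q$ for $q-p\succeq0$. The norm $\|\cdot\|$ on polynomials is submultiplicative. The Euclidean norm of a tensor is $|\cdot|_2$, and $\bm b_1,\dots,\bm b_B$ is the standard basis of $\RR^B$. Implied constants depend only on $U$ and on the generator, both of which are fixed.

\section{The Rank Principle: Theorem~\ref{thm:rank}}

Let $\bm r_i\in\RR^B$ be the rows of $\bm R$ and $\bm e_j\in\RR^B$ the columns of $\bm E$, so that the equations are $\la\bm r_i,\bm e_j\ra=\delta_{ij}$. At a large scale they look like the equations $\bm R\bm E=\bm 0$, which have many real solutions. We will build the pseudosolution from points of
\[
\mathcal Z:=\{(\bm R,\bm E):\bm R\bm E=\bm0,\ \text{all entries lie in }[-1,1]\}.
\]
Call a polynomial \emph{harmonic} if it is annihilated by every operator $\sum_{c=1}^B\partial^2/\partial R_{ic}\partial E_{cj}$. The homogeneous parts of a harmonic polynomial are harmonic.

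\subsection{Removing Traces}

Consider tensors with at most $h$ slots, each a copy of $\RR^B$ and each designated \emph{left} or \emph{right}. A tensor is \emph{traceless} if contracting any left slot with any right slot gives zero. For a partial matching $M$ of left slots to right slots, let $\mathcal T_M$ be the space of tensors $\bm I_M\otimes\bm x$. Here $\bm I_M$ places an identity matrix on each matched pair, and $\bm x$ is a traceless tensor on the remaining slots. The following is a quantitative form of a classical decomposition \cite{Weyl}.

\begin{proposition}\label{prop:trace}
Every tensor $\bm x$ is uniquely a sum of tensors $\bm y_M\in\mathcal T_M$, and $\sum_M|\bm y_M|_2^2\le2|\bm x|_2^2$.
\end{proposition}
\begin{proof}
The orthogonal complement of the traceless tensors is spanned by tensors having an identity matrix on one pair of slots. By induction on the number of slots, the spaces $\mathcal T_M$ therefore span.

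Let $M\ne M'$, $\bm y=\bm I_M\otimes\bm x\in\mathcal T_M$ and $\bm y'=\bm I_{M'}\otimes\bm x'\in\mathcal T_{M'}$. Superimposing the two matchings gives paths and cycles, where a shared edge counts as a cycle. If a path has a positive length and both ends unmatched in the same matching, then $\la\bm y,\bm y'\ra$ contains a trace of $\bm x$ or $\bm x'$ and is zero. Otherwise $|M|=|M'|$, and $\la\bm y,\bm y'\ra$ equals $B^{\#\text{cycles}}$ times the inner product of $\bm x$ with a permutation of $\bm x'$.

Put $s=|M\setminus M'|$. There are at most $|M|-s/2$ cycles, and $|\bm y|_2=B^{|M|/2}|\bm x|_2$. Hence $|\la\bm y,\bm y'\ra|\le B^{-s/2}|\bm y|_2|\bm y'|_2$. Given $M$ and $s$, there are at most $h^{3s}$ choices of $M'$. Since $\sum_{s\ge1}(h^3/\sqrt B)^s\le1/2$, we obtain
\[
\Big|\sum_M\bm y_M\Big|_2^2\ge\frac12\sum_M|\bm y_M|_2^2
\]
for all $\bm y_M\in\mathcal T_M$. This gives uniqueness and the bound.
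\end{proof}

Label each left slot $s$ by some $i_s\in[D]$ and each right slot $t$ by some $j_t\in[D]$. Contracting a tensor $\bm x$ with the vectors $\bm r_{i_s}$ and $\bm e_{j_t}$ gives a polynomial. Every monomial arises in this way from a basis tensor, uniquely up to reordering the slots. By Proposition~\ref{prop:trace}, the polynomial can be written as
\[
\sum_M\ \prod_{(s,t)\in M}\la\bm r_{i_s},\bm e_{j_t}\ra\cdot q_M,
\]
where each $q_M$ comes from a traceless tensor and so is harmonic. Define its image under $\pi$ by replacing each displayed inner product by $\delta_{i_sj_t}$. The decomposition is linear in $\bm x$ and commutes with reordering slots. Thus $\pi$ is a well-defined linear map on polynomials of degree at most $h$, with the following properties.
\begin{enumerate}
\item[(P1)] $\pi(1)=1$ and $\pi(\la\bm r_i,\bm e_j\ra p)=\delta_{ij}\pi(p)$.
\item[(P2)] $\pi(p)$ is harmonic, and $p\equiv\pi(p)$ with degree at most $\deg p$.
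\item[(P3)] If $p$ is homogeneous of degree $j$, then $\deg\pi(p)\le j$, and the degree $j$ part of $\pi(p)$ agrees with $p$ on $\mathcal Z$.
\item[(P4)] $\|\pi(p)\|\le B^{O(h)}\|p\|$.
\end{enumerate}
For (P1), multiplying by $\la\bm r_i,\bm e_j\ra$ adds one pair to every matching in the decomposition. For (P4), there are at most $(h+1)^h$ matchings, and each component of a basis tensor has at most $B^h$ entries, bounded by $\sqrt2$.

\subsection{Harmonic Polynomials on $\mathcal Z$}

We next show that a harmonic polynomial cannot be small on $\mathcal Z$. View a tensor $\varphi$ as a multilinear form. Let $|\varphi|_0$ be its supremum over arguments in the unit ball such that every left argument is orthogonal to every right argument.

\begin{proposition}\label{prop:entries}
If $\varphi$ is traceless with $m\le h$ slots, then its entries are at most $(6h^2)^m|\varphi|_0$ in absolute value.
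\end{proposition}
\begin{proof}
Assume $m\ge1$. Let $|\varphi|_1$ be the same supremum without the orthogonality requirement. Fix $\kappa>0$, and use the norm $|\varphi|:=\max(|\varphi|_0,\kappa|\varphi|_1)$.

For distinct $c,f\in[B]$ and real $\zeta$, define $\varphi_\zeta$ by applying
\[
\bm u\mapsto\bm u-\zeta u_c\bm b_f\ \text{ to left arguments},\qquad
\bm v\mapsto\bm v+\zeta v_f\bm b_c\ \text{ to right arguments}.
\]
These maps preserve $\la\bm u,\bm v\ra$. Hence $\varphi_\zeta$ is traceless, and $|\varphi_\zeta|\le(1+1/h)^h|\varphi|\le3|\varphi|$ for $|\zeta|\le1/h$. It is a polynomial of degree at most $h$ in $\zeta$. By Bernstein's inequality, its derivative $\partial_{cf}\varphi$ at $\zeta=0$ satisfies $|\partial_{cf}\varphi|\le3h^2|\varphi|$. This derivative is traceless too.

Let $A_j$ be the supremum of $|\varphi(x)|$ over traceless $\varphi$ with $|\varphi|\le1$ and index tuples $x\in[B]^m$ having at least $j$ distinct indices. These numbers are finite, $A_0=A_1$, and $A_m\le1$.

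Let $x$ have exactly $j<m$ distinct indices. If no index occurs on both sides, then $|\varphi(x)|\le1$. Otherwise, some index $c$ occurs in a right slot $t$ and in a nonempty set $J$ of left slots. Let $x^f$ be $x$ with slot $t$ changed to $f$, and let $x^{f,s}$ also have slot $s$ changed to $f$. For every $f$ not occurring in $x$,
\[
\varphi(x)=(\partial_{cf}\varphi)(x^f)+\sum_{s\in J}\varphi(x^{f,s}),
\]
and $x^f$ has $j+1$ distinct indices. Average this over the at least $B/2$ such $f$. Since $\sum_{f\in[B]}\varphi(x^{f,s})=0$, the sum over these $f$ is minus the sum over the at most $h$ indices occurring in $x$. Each tuple in the latter sum has at least $j-1$ distinct indices. Therefore
\[
A_j\le\max\Big(1,\ 3h^2A_{j+1}+\frac{2h^2}{B}A_{j-1}\Big)\qquad(1\le j<m).
\]
For $A:=\max_jA_j(6h^2)^{j-m}$, this gives $A\le\max(1,A/2+12h^4A/B)$, and so $A\le1$. Now let $\kappa\to0$.
\end{proof}

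\begin{proposition}\label{prop:measure}
There is a random point $\bm\omega\in\mathcal Z$ such that $\mathbb E\,q(\bm\omega)^2\ge(BD)^{-O(h)}\|q\|^2$ for every homogeneous harmonic $q$ of degree at most $h$.
\end{proposition}
\begin{proof}
Let $q$ have degree $m$, and label $m$ slots as before. Define $\varphi$ to be the $m$th derivative of $q$ in the directions that move $\bm r_{i_s}$ by the argument in left slot $s$, and $\bm e_{j_t}$ by the argument in right slot $t$. It is traceless because $q$ is harmonic.

For directions $\bm d_1,\dots,\bm d_m$, this derivative equals the average of $\epsilon_1\cdots\epsilon_m\,q(\sum_l\epsilon_l\bm d_l)$ over signs $\epsilon_l$. If the arguments are as in the definition of $|\varphi|_0$, each point $\sum_l\epsilon_l\bm d_l$ lies in $m\mathcal Z$. So $|\varphi|_0\le m^m\sup_{\mathcal Z}|q|$. Every coefficient of $q$ is bounded by an entry of some such $\varphi$, and there are at most $(2BD+1)^h$ monomials. Proposition~\ref{prop:entries} now gives
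\[
\|q\|\le(BD)^{O(h)}\sup_{\mathcal Z}|q|.
\]

For each degree, take a basis $(q_\alpha)$ of the homogeneous harmonic polynomials. Choose equally many points $\bm\omega_\beta\in\mathcal Z$ maximizing $|\det(q_\alpha(\bm\omega_\beta))|$. The maximum is positive by the last display. Cramer's rule gives $\sup_{\mathcal Z}|q|\le\sum_\beta|q(\bm\omega_\beta)|$. Let $\bm\omega$ be uniform on the list of all chosen points, which has length $(BD)^{O(h)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

Choose $K=(BD)^{O(h)}$ large enough that $\|\pi(p)\|\le K\|p\|$ in (P4) and $\mathbb E\,q(\bm\omega)^2\ge\|q\|^2/K$ in Proposition~\ref{prop:measure}. Put $\Lambda=2(h+1)K^2$, and define
\[
\mathcal L(p):=\sum_{j=0}^h\Lambda^{j^2}\,\mathbb E\,(\pi(p))_j(\bm\omega),
\]
where the subscript $j$ takes the homogeneous part of degree $j$. Condition 1 for a pseudosolution follows from (P1). For $p$ homogeneous of degree $j$, (P3) and (P4) give
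\begin{equation}\label{eq:scale}
|\mathcal L(p)|\le K\Lambda^{j^2}\|p\|,\qquad
|\mathcal L(p)-\Lambda^{j^2}\mathbb E\,p(\bm\omega)|\le K\Lambda^{j^2-1}\|p\|.
\end{equation}

Now let $2\deg p+\deg w\le h$, and put $q=\pi(p)$. By (P2), $\mathcal L(p^2w)=\mathcal L(q^2w)$. Let $q_j$ be the homogeneous parts of $q$, and set $a_j=\Lambda^{2j^2}\|q_j\|$. Since $(i+j)^2=2i^2+2j^2-(i-j)^2$, the bounds \eqref{eq:scale} give
\[
\mathcal L(q_j^2)\ge\Big(\frac1K-\frac K\Lambda\Big)a_j^2,\qquad
|\mathcal L(q_iq_j)|\le\frac K\Lambda a_ia_j\quad(i\ne j).
\]
Summing these,
\[
\mathcal L(q^2)\ge\frac1{2K}\sum_ja_j^2\ge\frac{\|q\|^2}{2(h+1)K}.
\]
On the other hand, $|\mathcal L(q^2(w-1))|\le K\Lambda^{h^2}\|q\|^2\|w-1\|$. Hence $\mathcal L(p^2w)\ge0$ whenever $\|w-1\|\le\Lambda^{-h^2-1}$. As $\Lambda^{h^2+1}=(BD)^{O(h^3)}$, the proof is complete. \qed

\section{Refutations of Small Weight: Lemma~\ref{lem:robust}}

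Put $T=n^k$ and $\tau=\log T$. We may assume that $\tau$ exceeds any given constant. We describe a circuit whose \emph{cells} hold strings of $O(\tau)$ bits. Each cell is a prescribed function of at most three distinct earlier cells, and cells with no arguments are constants.

\subsection{The Circuit}

Let $\mathbb F$ be the field with $2^{\lceil3\log\tau\rceil}$ elements.

\paragraph{The computation.}
There are $T$ layers, each of $T$ cells with values in $\mathbb F$. Cell $(i,x)$ records the symbol in position $x$ after $i$ steps of $U$, together with the state if the head is there. Layer $0$ consists of constants. Cell $(i+1,x)$ is a function of the cells $(i,x-1)$, $(i,x)$ and $(i,x+1)$, with positions read modulo $T$. We extend this function arbitrarily to all field elements. The \emph{output cell} is $(T-1,0)$.

\paragraph{Short hashes.}
Put $\ell=\lceil\tau/\log\tau\rceil$ and $L=\lceil\tau/\log\ell\rceil$. Pad each layer with constants to length $\ell^L$, and place an $\ell$-ary tree of height $L$ above it.

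For a seed $r=(r_1,\dots,r_L)\in\mathbb F^L$, a node at height $s$ whose children have values $y_1,\dots,y_\ell$ gets the value $\sum_iy_ir_s^{i-1}$. The circuit has a cell for this value for every choice of $r_1,\dots,r_s$. It also has a cell for the tuple $(y_1,\dots,y_\ell)$ for every choice of $r_1,\dots,r_{s-1}$, built by successive concatenation. The value cell is a function of the tuple cell alone. Tuples and seeds both have $O(\tau)$ bits.

\paragraph{Long hashes.}
We need a regular multigraph whose symmetric transition matrix $\bm P$ has all nontrivial eigenvalues at most $1/\tau$ in absolute value. Take the $O(\log\tau)$th power of the Margulis--Gabber--Galil expander on $\mathbb Z_M^2$ \cite[Section 8]{HLW}. Here $M$ is the least power of two with $M^2\ge|\mathbb F|^L$. Reading off bits, we regard a uniform vertex $r$ as a uniform seed.

Put $j=\lceil12\tau/\log\tau\rceil+1$. For every layer and every walk with $s\le j$ vertices, there is a cell holding the $s$ root values for the seeds on the walk. For $s=1$ it copies a root. For $s>1$ it concatenates the cell of the shorter walk with a root. Walks and their values both have $O(\tau)$ bits.

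\subsection{The Equations}

For a cell $c$, introduce an unknown $Y_{c,u}$ for every prefix $u$ of a possible value. Impose
\[
Y_{c,\emptyset}=1,\qquad Y_{c,u}=Y_{c,u0}+Y_{c,u1},\qquad Y_{c,v}Y_{c,v'}=0,
\]
for proper prefixes $u$ and distinct full values $v,v'$. If $c$ has arguments $c_i$, impose $Y_{c,v}\prod_iY_{c_i,v_i}=0$ whenever $v$ is not the prescribed function of the $v_i$. Finally, impose that the unknown for the accepting value of the output cell is zero.

Unknowns and equations are indexed by $O(\tau)$ bits, and each equation is computable from its index and $z$ in space $O(\tau)$. We pad the indices to a length $C_1\tau$, from which the generator can recover $\tau$, and let unused indices give $0=0$. After enlarging the work alphabet, this is a uniform system of length $C_1k$. If $U$ does not accept, the indicators of the true values and their prefixes form a solution.

\subsection{The Refutation}

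Suppose $U$ accepts. Below, each relation $\equiv$ or $\preceq$ has degree $O(1)$ and weight $T^{O(1)}$. We will only add $T^{O(1)}$ relations, with coefficients at most $T^{O(1)}$, and only a bounded number of multiplications will be nested.

For a function $F$ of the values of a bounded number of cells, put $[F]=\sum_vF(v)\prod_cY_{c,v_c}$. Telescoping gives $\sum_vY_{c,v}\equiv1$, where $v$ runs over full values. Consequently, up to $\equiv$, the polynomial $[F]$ is unchanged by adding irrelevant cells, and $[F][F']\equiv[FF']$. Also, $[F]\equiv0$ if $F$ vanishes on all tuples of values obeying the gates among those cells. Taking a square root shows that $[F]\succeq0$ if $F$ is nonnegative on those tuples. We use this only for $|F|=O(1)$.

Let $a_c$ be the unknown for the true value of $c$, and put $\bar a_c=1-a_c$. The preceding paragraph gives the following.
\begin{enumerate}
\item[(G1)] $a_c^2\equiv a_c$ and $\bar a_c^2\equiv\bar a_c$. Thus inequalities may be multiplied by $a_c$ or $\bar a_c$, as well as by squares.
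\item[(G2)] $\bar a_c\preceq\sum_i\bar a_{c_i}$, where the $c_i$ are the arguments of $c$.
\item[(G3)] If $c$ copies or concatenates its arguments, then $a_c\equiv\prod_ia_{c_i}$. In particular, $a_c\preceq a_{c_i}$.
\item[(G4)] If $c$ is a tuple cell and the cells $c_\rho$ are its hashes for $\rho\in\mathbb F$, then $\avg_\rho a_{c_\rho}\preceq a_c+\ell/|\mathbb F|$.
\end{enumerate}
For (G4), each $a_{c_\rho}$ is equivalent to a function of the value of $c$ alone. A wrong tuple has the right hash for fewer than $\ell$ values of $\rho$.

Let $A_i$ be the average of $a_c$ over the cells $c$ for walks with $j$ vertices in layer $i$. Put $p_i=1-A_i$.

\begin{proposition}\label{prop:detect}
For all $i$ and $x$, we have $\bar a_{(i,x)}A_i\preceq T^{-3}\bar a_{(i,x)}$.
\end{proposition}
\begin{proof}
Write $e=\bar a_{(i,x)}$, and write $a_r$ for $a_c$ when $c$ is the root for the seed $r$ in layer $i$. Apply (G3) and (G4) along the path from the leaf $x$ to the root, averaging over seeds. Since $L\ell/|\mathbb F|\le1/\tau$, we get $\avg_ra_r\preceq a_{(i,x)}+1/\tau$. Multiplying by $e$,
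\begin{equation}\label{eq:base}
e\avg_ra_r\preceq e/\tau.
\end{equation}

We now carry out the expander walk argument of \cite{AKS} inside SOS. Let $w_s(r)$ be the average of $a_c$ over the cells for walks with $s$ vertices ending at $r$. This is a \emph{linear} form in the unknowns. Put $Q_s=\avg_rw_s(r)^2$, and write
\[
(\bm Pw_s)(r)=\mu+u(r),\qquad\mu=\avg_rw_s(r).
\]
Both $Q_s-\mu^2$ and $\tau^{-2}Q_s-\avg_ru(r)^2$ are positive semidefinite quadratic forms, and hence sums of squares.

By (G3), $w_{s+1}(r)\equiv a_r(\mu+u(r))$. The identity
\[
2a\mu^2+2u^2-a(\mu+u)^2=a(\mu-u)^2+2(1-a)u^2
\]
then gives $w_{s+1}(r)^2\preceq2a_r\mu^2+2u(r)^2$. Average over $r$, multiply by $e$, and use \eqref{eq:base} multiplied by $\mu^2$. The result is
\[
eQ_{s+1}\preceq\Big(\frac2\tau+\frac2{\tau^2}\Big)eQ_s\preceq\frac4\tau\,eQ_s.
\]
Chaining these inequalities takes only a linear combination, so the degree does not grow with $s$. Since $Q_1\preceq1$ and $4/\tau\le\tau^{-1/2}$, we obtain $eQ_j\preceq T^{-6}e$. Finally, $\frac12(T^{-3}+T^3Q_j)-A_i$ is a sum of squares. Multiplying it by $e$ completes the proof.
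\end{proof}

Put $E_i=\sum_x\bar a_{(i,x)}$. By (G2), applied through the trees and then through one step of the computation,
\[
p_0\preceq0,\qquad p_{i+1}\preceq jE_{i+1}\preceq3jE_i.
\]
Multiply the second inequality by $A_i$, which is an average of the $a_c$. Proposition~\ref{prop:detect} gives $A_ip_{i+1}\preceq3jT^{-3}E_i$. Also $p_ip_{i+1}\preceq p_i$ by (G1). Adding these,
\begin{equation}\label{eq:step}
p_{i+1}\preceq p_i+3jT^{-3}E_i.
\end{equation}
For $e=\bar a_{(i,x)}$, we likewise have $e=eA_i+ep_i\preceq T^{-3}e+p_i$, so that
\begin{equation}\label{eq:cell}
\bar a_{(i,x)}\preceq2p_i.
\end{equation}
Thus $E_i\preceq2Tp_i$. Since $6j\le T$ and $p_i\succeq0$, \eqref{eq:step} becomes
\[
p_{i+1}\preceq(1+1/T)\,p_i.
\]
Combining these inequalities needs coefficients at most $(1+1/T)^T<3$. It gives $p_{T-1}\preceq0$, and then $\bar a_{(T-1,0)}\preceq0$ by \eqref{eq:cell}. The true value of the output cell is the accepting one, so the last equation of the system says that $a_{(T-1,0)}=0$. Hence $1\preceq0$. Increasing $C_1$ if necessary proves Lemma~\ref{lem:robust}. \qed

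\section{Compression: Lemma~\ref{lem:compress}}

We represent the values of the unknowns as products of matrices, as in the theory of weighted automata and regular sequences \cite{AS}. A few matrix identities then imply all the equations. Theorem~\ref{thm:rank} will allow the matrices to be small.

\subsection{Describing the System by Automata}

An \emph{automaton} will mean a deterministic machine with states arranged in layers $0,\dots,k$. It reads a word $w\in\Sigma^k$ and writes one letter of $\Sigma$ for each letter read. Each state $p$ in the last layer carries a pair $(\alpha_p,\beta_p)\in\{(1,0),(0,0),(0,1)\}$. Given unknowns $(X_c)_{c\in\Sigma^k}$, the automaton's \emph{value} on $w$ is $\alpha_pX_c+\beta_p$, where $p$ is its final state and $c$ is the word written. A \emph{rule} consists of six automata, with values $f_1(w),\dots,f_6(w)$, and it asserts that
\begin{equation}\label{eq:rule}
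f_1(w)f_2(w)f_3(w)f_4(w)=f_5(w)+f_6(w)\qquad\text{for all }w\in\Sigma^k.
\end{equation}

Write a configuration of the generator as a word of length $k$. Each letter is a block of $\log n$ work cells. The block containing the work head also records the state and both head positions. Let $\Sigma$ consist of pairs of such letters, with single letters identified with diagonal pairs. Then $|\Sigma|=n^{O(1)}$. We may assume that there is exactly one halting configuration $c(u)$ for each output $Y_u$, and one for each of the outputs $0$ and $1$.

Impose the following equations.
\begin{enumerate}
\item $X_c=X_{c'}$ whenever $c'$ follows $c$ in one step.
\item $X_c=0$ and $X_c=1$, respectively, for the two halting configurations with constant output.
\item $X_{c_1}X_{c_2}X_{c_3}X_{c_4}=X_{c_5}+X_{c_6}$ whenever $c_1,\dots,c_6$ are the six initial configurations for some $v$.
\end{enumerate}
These are expressed by $O(1)$ rules, whose automata have $(nk)^{O(1)}$ states and can be constructed in that time. For the first family, $w$ encodes the pair $(c,c')$. An automaton checks that this is a valid step by remembering the previous letter and whether it has seen the head; the string $z$ is built into its transitions. The other two families are handled letter by letter. On words of the wrong form, all six values are zero.

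A solution of the uniform system in $\{0,1\}$ gives a solution of the rules in $\{0,1\}$. Indeed, let $X_c$ be the value of the output reached from $c$, or zero if there is none.

Conversely, put $Y_u:=X_{c(u)}$. A halting computation has at most $|\Sigma|^k$ steps. By telescoping, every equation of the uniform system follows from the rules with degree $O(1)$ and weight $n^{O(k)}$.

\subsection{The Small System}

Let $B=30(3h)^6$. The unknowns of $\mathcal S$ are the entries of the following objects on $\RR^B$:
\begin{itemize}
\item a vector $\bm X$, a row vector $\bm\varepsilon$, and a bilinear map $*:\RR^B\times\RR^B\to\RR^B$;
\item a matrix $\bm S_\sigma$ for each letter $\sigma$;
\item a matrix $\bm A_p$ and a vector $\bm u_p$ for each state $p$ of each automaton;
\item vectors $\bm f_1,\dots,\bm f_6,\bm g_2,\bm g_3$ for each rule.
\end{itemize}
The equations are as follows. For each letter $\sigma$ and all standard basis vectors $\bm v,\bm v'$,
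\begin{equation}\label{eq:mult}
\bm S_\sigma(\bm v*\bm v')=(\bm S_\sigma\bm v)*(\bm S_\sigma\bm v'),\qquad
\bm\varepsilon(\bm v*\bm v')=(\bm\varepsilon\bm v)(\bm\varepsilon\bm v').
\end{equation}
For each transition $p\to p'$ that reads $\sigma$ and writes $o$, and each final state $q$,
\begin{equation}\label{eq:trans}
\bm S_\sigma\bm A_p=\bm A_{p'}\bm S_o,\qquad\bm S_\sigma\bm u_p=\bm u_{p'},\qquad
\bm\varepsilon\bm A_q=\alpha_q\bm\varepsilon,\qquad\bm\varepsilon\bm u_q=\beta_q.
\end{equation}
For each rule, whose automata have initial states $p_1,\dots,p_6$,
\begin{equation}\label{eq:small}
\bm f_l=\bm A_{p_l}\bm X+\bm u_{p_l},\qquad
\bm g_2=\bm f_1*\bm f_2,\qquad\bm g_3=\bm g_2*\bm f_3,\qquad\bm g_3*\bm f_4=\bm f_5+\bm f_6.
\end{equation}
These equations have degree at most 3 and total size $(nh)^{O(1)}$.

\subsection{Proof of Lemma~\ref{lem:compress}: Refutations}

For a vector $\bm v$ and $w\in\Sigma^k$, put
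\[
\bm v[w]:=\bm\varepsilon\bm S_{w_k}\cdots\bm S_{w_1}\bm v,
\]
and substitute $X_c:=\bm X[c]$. Moving the matrices $\bm S_{w_i}$ inward one at a time, using \eqref{eq:mult} and \eqref{eq:trans}, gives
\[
(\bm v*\bm v')[w]\equiv\bm v[w]\,\bm v'[w],\qquad\bm f_l[w]\equiv f_l(w).
\]
Here $\bm v$ and $\bm v'$ are any of the unknown vectors. Each derivation has $O(k)$ steps, and each multiplier is a sum of $B^{O(k)}$ monomials of degree $O(k)$.

Together with \eqref{eq:small}, these relations derive every instance of \eqref{eq:rule} with degree $O(k)$ and weight $B^{O(k)}$. Each $\bm X[c]$ has degree $k+2$ and norm at most $B^{k+1}$. Substituting into the given refutation therefore gives a refutation of $\mathcal S$ of degree $O(k)$ and weight $(nh)^{O(k)}$.

\subsection{Proof of Lemma~\ref{lem:compress}: Pseudosolutions}

Suppose the rules have a solution in $\{0,1\}$. We first solve \eqref{eq:mult}--\eqref{eq:small} exactly in a larger dimension. Take the space of real functions on words of length at most $k$, which has dimension $D=n^{O(k)}$. Let $*$ be the pointwise product, and let $\bm\varepsilon$ be evaluation at the empty word. Define $(\bm S_\sigma\bm v)(w)=\bm v(\sigma w)$, interpreted as zero if $|w|=k$. Let $\bm X$ be the given solution on words of length $k$, and zero on shorter words.

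Let $p$ be a state in layer $i$, and let $|w|=k-i$. Suppose that the automaton, started at $p$ on $w$, writes $c$ and ends at $q$. Set
\[
(\bm A_p\bm v)(w)=\alpha_q\bm v(c),\qquad\bm u_p(w)=\beta_q.
\]
On words of other lengths, set both to zero. Then \eqref{eq:mult} and \eqref{eq:trans} hold by inspection. Define $\bm f_l,\bm g_2,\bm g_3$ by \eqref{eq:small}. The last equation of \eqref{eq:small} is then \eqref{eq:rule}. All of these objects have entries in $\{0,1\}$.

Now pass to dimension $B$ using unknown matrices $\bm R\in\RR^{D\times B}$ and $\bm E\in\RR^{B\times D}$. Replace
\[
\text{each vector }\bm v\text{ by }\bm E\bm v,\qquad
\bm\varepsilon\text{ by }\bm\varepsilon\bm R,\qquad
\text{each matrix }\bm A\text{ by }\bm E\bm A\bm R,
\]
and replace the product by $(\bm v,\bm v')\mapsto\bm E(\bm R\bm v*\bm R\bm v')$. Each unknown of $\mathcal S$ becomes a polynomial in $(\bm R,\bm E)$ of degree at most 3 and norm at most $D^3$.

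In each equation $g$ of $\mathcal S$, every composition of two objects now produces a factor $\bm R\bm E$. Replacing these factors by $\bm I_D$ leaves the corresponding equation in dimension $D$, with $\bm E$ applied to its output and $\bm R$ to its inputs. That equation holds. Thus $g\equiv0$ follows from $\bm R\bm E=\bm I_D$ with degree at most $3\deg g$.

Compose this substitution with the pseudosolution of degree $3h$ from Theorem~\ref{thm:rank}. The substitution multiplies the norm of a polynomial of degree at most $h$ by at most $D^{3h}$. We obtain an $(h,K)$-pseudosolution of $\mathcal S$ with $K=D^{3h}(BD)^{O(h^3)}=(nh)^{O(h^4)}$. \qed

\section{Passing to the Hypercube: Lemma~\ref{lem:cube}}

\subsection{The Quadratic Form}

Put $b=4H$ and $\Theta=4HK$. For each unknown $y_\nu$ of $\mathcal S$, take a block of $b$ variables $\xi_{\nu,i}\in\{0,1\}$. We call these the \emph{base variables}. Set $s_\nu=\sum_i(2\xi_{\nu,i}-1)$. For each equation $g$, expand $g(\Theta\bm s)$ as a multilinear polynomial $G_g$ in the base variables.

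For each set $J$ of two or three base variables, add a variable $\xi_J\in\{0,1\}$. Fix a decomposition $J=J'\sqcup\{u\}$, identifying singletons with base variables, and put
\[
\Gamma_J:=\xi_{J'}\xi_u-2\xi_J(\xi_{J'}+\xi_u)+3\xi_J.
\]
Then $\Gamma_J\ge0$, with equality exactly when $\xi_J=\xi_{J'}\xi_u$, and $\Gamma_J\ge1$ otherwise. Let $\widehat G_g$ be the affine function obtained from $G_g$ by replacing each product over $J$ by $\xi_J$. Define
\[
P:=\sum_g\widehat G_g^2+\sum_J\Gamma_J.
\]
Write every $0/1$ variable as $(1+x_0x_u)/2$, where $x_0$ is one additional sign. Then $-8P=\bm x^\top\bm W\bm x$ on the hypercube, for a symmetric integer matrix $\bm W$ of the stated size. The constant term is placed on the diagonal.

\subsection{Proof of Lemma~\ref{lem:cube}: Refutations}

Let $\tE$ have degree $d\ge4t+20$, and put $\eta=\tE P$. Every term of $P$ has nonnegative pseudoexpectation. The inequality
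\[
\Big(\xi_J-\prod_{u\in J}\xi_u\Big)^2\le\Gamma_J+\Gamma_{J'}
\]
holds pointwise, with $\Gamma_{J'}=0$ for a singleton, and it involves at most six signs. So its left side has pseudoexpectation at most $\eta$. The triangle inequality for the seminorm $(\tE p^2)^{1/2}$ gives
\[
(\tE G_g^2)^{1/2}\le(1+\|G_g\|)\sqrt\eta\le(SHK)^{O(1)}\sqrt\eta.
\]
Substitute $\bm y=\Theta\bm s$ in the refutation and apply $\tE$. By the Cauchy--Schwarz inequality,
\[
1\le\sum_g\big|\tE\,G_g\,p_g(\Theta\bm s)\big|\le(SHK)^{O(1)}\sqrt\eta\cdot(\Theta b)^tK'.
\]
This is the required lower bound on $\eta$.

\subsection{Proof of Lemma~\ref{lem:cube}: Pseudosolutions}

For a function $p$ of the base variables with degree at most $b$, let $\Sym(p)$ be its conditional average given the block sums $\bm s$. This is a polynomial in $\bm s$ of degree at most $\deg p$. It is unique among polynomials of degree at most $b$ in each variable. We use the following decomposition, due to Blekherman.

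\begin{proposition}[{\cite[Appendix B]{LPWY}; see also \cite{FM}}]\label{prop:blek}
For a single block, there are functions $f_\alpha$, with levels $|\alpha|\le b/2$, such that every function of degree $t\le b/2$ equals $\sum_\alpha c_\alpha(s)f_\alpha$ for polynomials $c_\alpha$ of degree at most $t-|\alpha|$. Moreover, $\Sym(f_\alpha f_\beta)=0$ for $\alpha\ne\beta$, and
\[
\Sym(f_\alpha^2)=\prod_{0\le i<|\alpha|}\Big(1-\frac{s^2}{(b-2i)^2}\Big).
\]
\end{proposition}
\noindent
(The $f_\alpha$ of level $j$ form a suitably scaled orthogonal basis of the span of the products of $j$ differences of disjoint pairs of variables.)

Apply this in each block to every monomial. For any $p$ of degree at most $3H/2$, we obtain
\begin{equation}\label{eq:sym}
\Sym(p^2)=\sum_\alpha c_\alpha(\bm s)^2w_\alpha(\bm s),\qquad2\deg c_\alpha+\deg w_\alpha\le3H.
\end{equation}
Each $w_\alpha$ is a product of at most $3H/2$ factors of the form $1-s_\nu^2/\gamma^2$, with $\gamma\ge1$.

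Let $\mathcal L$ be a $(3H,K)$-pseudosolution of $\mathcal S$. For $p$ of degree at most $3H$ in the base variables, define
\[
\tE p:=\mathcal L\big(\Sym(p)(\bm y/\Theta)\big).
\]
Then $\tE1=1$. We have
\[
\|w_\alpha(\bm y/\Theta)-1\|\le(1+\Theta^{-2})^{2H}-1\le1/K,
\]
so \eqref{eq:sym} shows that $\tE p^2\ge0$ when $\deg p\le3H/2$. Also $\tE G_g^2=\mathcal L(g^2)=0$, since $G_g$ is a function of $\bm s$.

Finally, substitute $x_0=1$ and $\xi_J=\prod_{u\in J}\xi_u$. This at most triples degrees, so it gives a degree $H$ pseudoexpectation on all the variables. Under the substitution, $\Gamma_J=0$ and $\widehat G_g=G_g$. Therefore $\tE P=0$, and $\SOS_H(\bm W)\ge0$. \qed

\section{Time Complexity: Theorems~\ref{thm:time}, \ref{thm:exp} and \ref{thm:red}}

\subsection{Proof of Theorem~\ref{thm:red}}

Take the uniform system of length $C_1k$ from Lemma~\ref{lem:robust}. Apply Lemma~\ref{lem:compress} with $h=3H$. Then apply Lemma~\ref{lem:cube} with $S=(nH)^{O(1)}$ and $K=(nH)^{O(H^4)}$.

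If $U$ does not accept in fewer than $n^k$ steps, then $\SOS_H(\bm W)\ge0$. If it does, the small system has a refutation of degree $O(k)$ and weight $(nH)^{O(k)}$. Hence $\SOS_d(\bm W)\le-(nH)^{-O(H^5)}$ for all even $d\ge Ck$. Multiply $\bm W$ by an integer $(nH)^{O(H^5)}$ to make this bound at most $-1$.

It remains to turn $\bm W$ into a graph. For $i<j$ with $W_{ij}<0$, add an edge $ij$ of weight $4|W_{ij}|$. For $i<j$ with $W_{ij}>0$, join $i$ to $j$ through a new vertex, by two edges of weight $4W_{ij}$. Put
\[
\theta:=-\operatorname{Tr}\bm W+\sum_{i<j:\,W_{ij}<0}2|W_{ij}|+\sum_{i<j:\,W_{ij}>0}6W_{ij}.
\]
The weight of a cut is at most $\bm x^\top\bm W\bm x+\theta$, and the difference is a sum of nonnegative functions of three variables. Equality holds when each new vertex receives the sign $-x_i$. Thus $\SOS_d(G)=\SOS_d(\bm W)+\theta$ for every even $d\ge6$. \qed

\subsection{Proof of Theorem~\ref{thm:time}}

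Let $n$ be the least power of two exceeding $\max(|z|,C)$. By the time hierarchy theorem \cite{CR} and the choice of $U$, there is an absolute $c_0>0$ with the following property. For all large $k$, no algorithm decides in time $O(n^{c_0k})$ whether $U$ accepts $z$ in fewer than $n^k$ steps.

Given $d$, put $k=\lfloor d/C\rfloor$ and $C'=\lceil\max(2C,7)\rceil$. For Part 1, apply Theorem~\ref{thm:red} with $H=d$. For Part 2, apply it with $H=n$. In either case, once $n$ is large, the graph can be padded with isolated vertices to have $N=n^{C'}$ vertices.

In Part 1, the weights have $O(d^5\log N)$ bits. In Part 2, they have at most $N$ bits, and $2\lceil N^c\rceil\le H$ provided $c\le1/(2C')$. An algorithm for either task, with running time $O(N^{cd})$, would therefore decide acceptance in time $O(n^{C'}+n^{C'cd})$. For a small enough absolute $c$ and all large $d$, this is $O(n^{c_0k})$, a contradiction. \qed

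\subsection{Proof of Theorem~\ref{thm:exp}}

The ellipsoid method places the problem in $\mathsf{EXPTIME}$. For hardness, any language in $\mathsf{EXPTIME}$ reduces in polynomial time to deciding whether $U$ accepts $z$ in fewer than $n^k$ steps, with $n$ and $k$ bounded by polynomials in $|z|$. Apply Theorem~\ref{thm:red} with $H=d^a$, where $d=2\lceil Ck\rceil$. The reduction runs in polynomial time. \qed

\end{document}
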